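\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\grp}{\mathsf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Sp}{Sp}
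\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title[Cup products on quantized symplectic orbifolds]{The Hochschild cohomology ring of a quantized symplectic orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hochschild cohomology ring of an arbitrary deformation quantization of a symplectic orbifold. For a holomorphic symplectic orbifold it is the Chen--Ruan cohomology ring. The same holds for finite quotients of smooth symplectic varieties, which proves a conjecture of Ginzburg and Kaledin. For a smooth symplectic orbifold it is the virtual orbifold cohomology ring. The product described by Pflaum, Posthuma, Tang and Tseng is the associated graded of this ring, and an example shows that the two need not be isomorphic.
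\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the cup product on the Hochschild cohomology of a quantized symplectic orbifold. Let the orbifold $X$ be presented by a proper \'etale groupoid $\grp$, and let $\cA$ be an invariant deformation quantization of the functions on the unit space. Once $\hbar$ is inverted, the Hochschild cohomology of $\cA\rtimes\grp$ is known as a vector space. It is the cohomology of the inertia orbifold $\tX$, shifted by the codimension $\ell$ of the fixed point sets. This was shown by Etingof and Oblomkov \cite{EO} for symmetric powers, by Dolgushev and Etingof \cite{DE} for finite quotients of affine varieties, and by Pflaum, Posthuma, Tang and Tseng \cite{PPTT} for smooth orbifolds.

Ginzburg and Kaledin \cite[(1.3)]{GK} conjectured that, for a finite quotient of a complex symplectic variety, the cup product is the orbifold product of Chen and Ruan \cite{CR}. For linear actions this follows from a theorem of Alvarez \cite{Alv}. There the product of two twisted sectors vanishes unless their codimensions add up, so neither the obstruction bundle nor the Gysin map plays a role. To our knowledge the conjecture has remained open in general. In the smooth category, the main theorem of \cite{PPTT} asserts that the same vanishing holds on every symplectic orbifold.

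We determine the product in both categories, for all orbifolds and all quantizations. Our main result is an isomorphism of $\C((\hbar))$-algebras
\[
 HH^\bullet(\cA\rtimes\grp)\cong H^{\bullet-\ell}(\tX,\C)((\hbar)),
\]
where the right hand side carries the product
\begin{equation}\label{eq:product}
 \alpha\cup\beta=m_*\big(\pr_1^*\alpha\wedge\pr_2^*\beta\wedge\eu(\Theta)\big).
\end{equation}
Here $m$ is the multiplication on the orbifold of pairs of loops and $\eu$ is the Euler class. In the holomorphic category $\Theta$ is the Chen--Ruan obstruction bundle, and the Ginzburg--Kaledin conjecture follows. In the smooth category $\Theta$ is the excess intersection bundle of the two fixed point sets. Then \eqref{eq:product} is the virtual product of Lupercio, Uribe and Xicot\'encatl \cite{LUX,GLSUX}. The formula of \cite{PPTT} is the leading term of \eqref{eq:product}. The other terms do not vanish in general, and that formula has to be corrected already for $\C P^2/\mathbb Z_2$.

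The new terms are zero on all cohomology sheaves, so a stalkwise computation does not detect them. We compute them in families. For a symplectic vector bundle with connection, we replace the exterior algebra in the Koszul resolution of the Weyl algebra by the Clifford algebra whose quadratic form is the curvature. The twisted cocycles then become rescaled elements of a spin group, and they can be multiplied exactly. A gauge transformation reduces an arbitrary quantization to this linear model.

Several ingredients have precedents. The gauge transformation is of the kind introduced by Fedosov \cite{Fed}. Clifford algebras occur in Shklyarov's formula \cite{Shk} for the cup product on Landau--Ginzburg orbifolds, and our differential is reminiscent of the noncommutative Weil algebra \cite{AM}. The normalization of the twisted cocycles by $\det(1-g)^{1/2}$ is due to Negron and Schedler, with Etingof \cite{NS}. The factorization in Section \ref{sec:constant} is a quaternionic form of a construction of Brady and Watt \cite{BW}, used much as Lehn and Sorger \cite{LS} use factorizations into transpositions.

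For the undeformed structure sheaf of a global quotient, Negron and Schedler \cite{NS} computed the associated graded ring, and C\u{a}ld\u{a}raru and Huang \cite{CH} proposed a formula for the full product when the group is abelian. We do not settle their conjectures, and we do not consider quantizations by algebroids. In a related direction, Mladenov \cite{Mla} proves formality for modules over a quantization supported on cleanly intersecting compact K\"ahler Lagrangians.

Section \ref{sec:outline} fixes the notation and states the steps of the proof. Section \ref{sec:local} localizes the problem on the inertia orbifold. Section \ref{sec:linear} treats the linear model, and Section \ref{sec:general} the general case. Section \ref{sec:consequences} contains the algebraic case and the comparison with \cite{PPTT}. The Appendix shows that our definition of Hochschild cohomology agrees with the bornological one used there.

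\section{Outline}\label{sec:outline}

Put $\Bbbk=\C[[\hbar]]$ and $K=\C((\hbar))$. We treat two cases in parallel. In the \emph{smooth case}, $\grp$ is a proper \'etale Lie groupoid with an invariant real symplectic form $\omega$ on $\grp_0$, and $\cO$ is the sheaf of smooth complex valued functions. In the \emph{holomorphic case}, $\grp$, $\omega$ and $\cO$ are holomorphic. Unless stated otherwise, dimensions are real in the first case and complex in the second. The orbifold $X$ has dimension $2n$ and need not be compact or effective. Sheaves, bundles and cohomology on an orbifold are the equivariant ones on a presenting groupoid. Our sign convention is $\{y^1,y^2\}=1$ for $\omega=dy^1\wedge dy^2$.

A \emph{quantization} is a $\grp$-equivariant sheaf $\cA$ of $\Bbbk$-algebras with $\cA/\hbar\cA=\cO$ which is locally $\cO[[\hbar]]$ with a bidifferential star product satisfying $[a,b]=\hbar\{a,b\}+O(\hbar^2)$. The transition maps and the action of $\grp$ are series of differential operators. Let $\cR$ be the quantization $\cA\,\hat\boxtimes\,\cA^{\mathrm{op}}$ of $\grp_0\times\grp_0$. Put $\Delta=(t,s):\grp_1\to\grp_0\times\grp_0$ and $\cM=\Delta_*t^{-1}\cA$. Then $\cM$ is the sheaf version of the diagonal bimodule of $\cA\rtimes\grp$. As in \cite{GK}, we define
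\begin{equation}\label{eq:def}
 HH^\bullet(\cA\rtimes\grp):=\Ext^\bullet(\cM,\cM)[\hbar^{-1}],
\end{equation}
where $\Ext$ is taken in $\grp\times\grp$-equivariant $\cR$-modules and carries the Yoneda product. We compose morphisms from left to right. The product will turn out to be graded commutative, so this choice does not matter.

Let $X_2$ be the orbifold of pairs $(g,h)$ of loops of $\grp$ at a common point. The maps $\pr_1,\pr_2,m:X_2\to\tX$ send $(g,h)$ to $g$, $h$ and $gh$, and $m$ is a proper immersion. On $X_2$ the pull-back $V$ of $TX$ carries the automorphisms $g$ and $h$.

More generally, let $V$ be any symplectic vector bundle, real or complex according to the case, with an action of a finite group $\Gamma$ generated by $g$ and $h$. We write $V^g$ and $V^{g,h}$ for the fixed subbundles, and $\ell_g$ and $\ell_{g,h}$ for their codimensions. Define
\[
 \Theta=\begin{cases}
 V/(V^g+V^h)&\text{in the smooth case},\\
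 (V\otimes H^{0,1}(C))^\Gamma&\text{in the holomorphic case}.
 \end{cases}
\]
Here $C\to\C P^1$ is the $\Gamma$-cover with three branch points and monodromies $g,h,(gh)^{-1}$. In the smooth case all bundles are oriented by an invariant compatible complex structure.

If $g$ acts on a complex vector space $U$ with eigenvalues $e^{2\pi\ii\theta_j}$, $0\le\theta_j<1$, put $\age_U(g)=\sum_j\theta_j$. For every representation $U$ of $\Gamma$ one has \cite{CR,FG,JKK}
\begin{equation}\label{eq:rank}
 \dim(U\otimes H^{0,1}(C))^\Gamma=\age_U(g)+\age_U(h)+\age_U((gh)^{-1})-\codim U^\Gamma.
\end{equation}
In the holomorphic case $2\age_V(g)=\ell_g$. So \eqref{eq:product} is then the Chen--Ruan product, with its usual grading, in the form given in \cite{FG,JKK}.

The first step expresses the algebra \eqref{eq:def} through sheaves on $\tX$.

\begin{main}\label{thm:local}
There are a complex $\cD$ of sheaves of $\Bbbk$-modules on $\tX$ and a morphism $\mu:m_*(\pr_1^{-1}\cD\otimes\pr_2^{-1}\cD)\to\cD$ such that $\mathbb H^\bullet(\tX,\cD)$, with the product induced by $\mu$, is $\Ext^\bullet(\cM,\cM)$. The sheaf $\cH^\ell(\cD)$ is a local system of free $\Bbbk$-modules of rank one. The other cohomology sheaves lie in degrees $\ell+1,\dots,2n$ and are killed by $\hbar$.
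\end{main}

Let $j:Z\to Y$ be a proper immersion with oriented normal bundle of real rank $d$. By adjunction and the Thom isomorphism, a morphism $j_*K_Z\to K_Y[r+d]$ in the derived category is the same as a class $c\in H^r(Z,K)$. It acts on cohomology by $\alpha\mapsto j_*(\alpha\wedge c)$. Hence, once $\cH^\ell(\cD)[\hbar^{-1}]$ is trivialized, $\mu$ becomes a cohomology class on $X_2$.

In Section \ref{sec:linear} we attach a class $c(V;g,h)\in H^\bullet(B,K)$ of this kind to the bundle of Weyl algebras of any $V\to B$ as above. The next two steps compute it and compare it with $\mu$.

\begin{main}\label{thm:linear}
For every symplectic vector bundle $V$ over an orbifold, with an action of a finite group generated by $g$ and $h$, one has $c(V;g,h)=\eu(\Theta)$.
\end{main}

\begin{main}\label{thm:compare}
The sheaf $\cH^\ell(\cD)$ has a canonical section $\sigma$ which trivializes it after inverting $\hbar$. In this trivialization, $\mu$ corresponds to the class $c(V;g,h)$ of the pull-back $V$ of $TX$ to $X_2$.
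\end{main}

Together these give the main result.

\begin{main}\label{thm:main}
For every quantization $\cA$ of a smooth or holomorphic symplectic orbifold $X$ there is a canonical isomorphism of graded $K$-algebras
\[
 HH^\bullet(\cA\rtimes\grp)\cong H^{\bullet-\ell}(\tX,\C)((\hbar)),
\]
where the right hand side has the product \eqref{eq:product}. It is the Chen--Ruan cohomology ring in the holomorphic case, and the virtual cohomology ring in the smooth case.
\end{main}

The definition of a quantization and formula \eqref{eq:def} also make sense for a smooth variety in the Zariski topology. In this setting we obtain the conjecture of \cite{GK}.

\begin{main}\label{thm:GK}
Let a finite group $\Gamma$ act by symplectic automorphisms on a smooth complex symplectic variety $M$, and let $\cA$ be a $\Gamma$-equivariant quantization of $\cO_M$. Then there is an isomorphism of graded $K$-algebras
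\[
 HH^\bullet(\cA\rtimes\Gamma)\cong H^\bullet_{CR}([M/\Gamma],\C)\otimes K.
\]
\end{main}

The last statement relates Theorem \ref{thm:main} to \cite{PPTT}.

\begin{main}\label{thm:smooth}
In the smooth case, \eqref{eq:def} is the bornological Hochschild cohomology algebra of the deformed convolution algebra, with $\hbar$ inverted. Its associated graded algebra for the filtration by $\ell$ is the algebra described in \cite[Sec.~2, Thm.~VII]{PPTT}. The two graded algebras are not isomorphic in general.
\end{main}

\section{Localization on the inertia orbifold}\label{sec:local}

\subsection{Twisted cocycles for the Moyal product}

Let $V$ be a symplectic vector space. Write $V_\C$ for its complexification in the smooth case, and for $V$ itself in the holomorphic case. Choose a basis $e_i$ with linear coordinates $y^i$, and put $\Pi^{ij}=\{y^i,y^j\}$. In this subsection $\cA$ is $\cO_V[[\hbar]]$ with the Moyal product. On $V\times V$ we use coordinates $(y,z)$, so that in $\cR$
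\[
 [y^i,y^j]=\hbar\Pi^{ij},\qquad [z^i,z^j]=-\hbar\Pi^{ij},\qquad [y^i,z^j]=0.
\]
We will often use that a map of $\hbar$-adically complete torsion free complexes is a quasi-isomorphism if it is one modulo $\hbar$. For sheaves we apply this to sections over small convex open sets.

For a symplectic subspace $N\subset V_\C$ put $\vol(N)=\prod_j u_j\wedge v_j$, where $u_j,v_j$ is a symplectic basis with $\omega(u_j,v_j)=1$. Let $\int:\Lambda V_\C\to\C$ be the coefficient of $\vol(V_\C)$.

For a linear symplectic map $k$, the module $\cM_k=\cR/\sum_i\cR\,(y^i-(kz)^i)$ is the bimodule $\cA$ twisted by $k$. It is supported on the graph $\{y=kz\}$. The elements $y^i-(kz)^i$ commute and form a regular sequence modulo $\hbar$. Hence $\cM_k$ has the free resolution
\begin{equation}\label{eq:koszul}
 Q_k=\cR\otimes\Lambda V_\C[2n],\qquad a\otimes c\mapsto\sum_i a\,(y^i-(kz)^i)\otimes e_i\wedge c,
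\end{equation}
with augmentation $a\otimes c\mapsto(\int c)\,[a]$.

A \emph{compatible metric} on $V$ is a reduction of the symplectic group to a maximal compact subgroup. This subgroup is $U(n)$ in the smooth case and the quaternionic unitary group $\Sp(n)$ in the holomorphic case. Suppose that $g$ preserves a compatible metric. Then $V_\C$ is the direct sum of the fixed space of $g$ and $N_g=(1-g)V_\C$, and $\det(1-g|_{N_g})>0$. Put
\begin{equation}\label{eq:nu}
 \nu_g=\epsilon_g\Big(\frac{\hbar}{2\pi}\Big)^{\ell_g/2}\det(1-g|_{N_g})^{1/2}\,\vol(N_g).
\end{equation}
Here $\epsilon_g=1$ in the holomorphic case. In the smooth case $\epsilon_g=\exp(-\pi\ii\age_V(g^{-1}))$, computed with any invariant compatible complex structure. The element $\nu_g$ does not depend on the metric and is multiplicative in direct sums. Since $(gv-v)\wedge\nu_g=0$ for all $v$, multiplication by $\nu_g$ is a closed morphism $Q_{gk}\to Q_k$ of degree $\ell_g$.

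\begin{lemma}\label{lem:moyal}
Identify $\{y=gkz=kz\}$ with $V^g$ by the coordinate $y$. Then
\[
 R\sHom_\cR(\cM_{gk},\cM_k)\simeq(\Omega^\bullet_{V^g}[[\hbar]],\hbar d)[-\ell_g],
\]
and multiplication by $\vol(N_g)$ corresponds to the function $1$. The same holds in the presence of smooth parameters.
\end{lemma}

\begin{proof}
The substitution $z\mapsto kz$ reduces the claim to $k=1$. The pairing $\int c\wedge c'$ identifies $\sHom(Q_g,\cM_1)$ with $\cA\otimes\Lambda V_\C$. Up to sign, the differential is
\[
 f\otimes c\mapsto\sum_i\big(y^i\star f-f\star(gy)^i\big)\otimes e_i\wedge c.
\]
Choose the basis adapted to $V^g\oplus N_g$. The terms with $e_i\in V^g$ add up to $\hbar\sum\Pi^{ij}\partial_jf\otimes e_i\wedge c$, which $\omega$ turns into $\hbar d$ along $V^g$. Modulo $\hbar$, the other terms form the Koszul differential of the regular sequence $(1-g)y$ defining $V^g$. So the complex is acyclic away from $V^g$. Near $V^g$, consider the multivector fields on $V^g$, extended constantly along $N_g$ and multiplied by $\vol(N_g)$. They form a subcomplex isomorphic to $(\Omega^\bullet_{V^g}[[\hbar]],\hbar d)[-\ell_g]$. Its inclusion is a quasi-isomorphism modulo $\hbar$, hence a quasi-isomorphism. The Koszul homotopies are given by radial integration, so they preserve smooth dependence on parameters.
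\end{proof}

\subsection{Darboux charts}

A \emph{Darboux chart} at $x\in\grp_0$ is an isomorphism from the germ at $0$ of $T_x\grp_0$, with the Moyal product, to the germ at $x$ of $(\grp_0,\cA)$. We require it to be given by a series of differential operators over a map whose derivative at $0$ is the identity. We need the following version of a standard fact.

\begin{lemma}\label{lem:darboux}
Let $B$ be a smooth orbifold, $f:B\to X$ a smooth map, and $\Gamma$ a finite group acting by automorphisms of $f$. Thus $\Gamma$ maps to the isotropy group of each point $f(b)$ and acts on $V=f^*TX$. Then there is a smooth family of $\Gamma$-equivariant Darboux charts $\tau_b$ at the points $f(b)$. Any two such families are joined by a family over $B\times\R$.
\end{lemma}

\begin{proof}
Germs of maps $y:(\grp_0,f(b))\to(V_b,0)$ with derivative the identity form a convex set. Partitions of unity and averaging therefore give a smooth family of them, equivariant for $\Gamma$ and for a groupoid presenting $B$. Moser's argument, with primitives taken by radial integration, makes these coordinates symplectic. Lift them to sections $\hat y^i$ of $\cA$, again by partitions of unity and averaging.

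Suppose that $[\hat y^i,\hat y^j]=\hbar\Pi^{ij}+\hbar^{k+1}\alpha^{ij}+\cdots$ with $k\ge1$. By the Jacobi identity, the two-form corresponding to $\alpha$ under $\omega$ is closed. Correcting $\hat y$ by $\hbar^k$ times its radial primitive removes $\alpha$. This does not shrink the domain, so in the limit $[\hat y^i,\hat y^j]=\hbar\Pi^{ij}$.

Symmetrized products of the $\hat y^i$ now define a homomorphism $T=\sum\hbar^jT_j$ from the polynomial Moyal algebra to $\cA$, where $T_0$ is the inclusion. The identity $T(y^i\star u)=\hat y^i\star T(u)$ expresses $[T_j,y^i]$ through $T_0,\dots,T_{j-1}$ and differential operators. By induction each $T_j$ is a differential operator, so $T$ extends to a Darboux chart.

All corrections are canonical, hence equivariant and smooth in $b$. They change nothing where the data already come from a Darboux chart. So the construction can be carried out on $B\times\R$ with prescribed values near $B\times\{0,1\}$.
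\end{proof}

\subsection{Reduction to a complex of sheaves}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The map $\Delta$ is a proper immersion, equivariant for the two-sided action of $\grp\times\grp$ on $\grp_1$. Choose an injective resolution $\cI$ of $t^{-1}\cA$ by equivariant $\Delta^{-1}\cR$-modules. Since $\Delta_*$ and $\Delta^{-1}$ are exact, $\Delta_*\cI$ is an injective resolution of $\cM$.

Over a small neighbourhood of a point $(y,z)$, the space $\grp_1$ is a disjoint union of graphs, one for each of the finitely many arrows $k:z\to y$. Accordingly $\cM=\bigoplus_k\cM_k$ and $\Delta_*\cI=\bigoplus_k\cI_k$, with $\cI_k$ supported on the graph of $k$. Each complex $\sHom(\cI_{k_0},\cI_{k_1})$ is supported on the intersection of two graphs. These complexes glue to an equivariant complex $\cD$ on the space of pairs of parallel arrows $(k_0,k_1)$. The quotient of this space by $\grp\times\grp$ is $\tX$, via $g=k_0k_1^{-1}$. The direct image of $\cD$ under the finite map $\tX\to X\times X$ is $\sHom(\Delta_*\cI,\Delta_*\cI)$. Thus $\mathbb H^\bullet(\tX,\cD)=\Ext^\bullet(\cM,\cM)$.

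In the same way, triples of parallel arrows give $X_2$, via $(g,h)=(k_0k_1^{-1},k_1k_2^{-1})$. The compositions $\cI_{k_0}\to\cI_{k_1}\to\cI_{k_2}$, summed over $k_1$, define $\mu$ and induce the Yoneda product. Finally, near a loop $g$ the complex $\cD$ is $R\sHom(\cM_g,\cM_1)$. Its cohomology sheaves are read off from Lemma \ref{lem:moyal} in a $g$-equivariant Darboux chart.
\end{proof}

\section{Cup product in the linear case}\label{sec:linear}

\subsection{The Clifford resolution}

Let $V$ be a symplectic vector bundle over a smooth orbifold $B$, real or complex according to the case. Let $\nabla$ be a symplectic connection with curvature $R$. Let $\Gamma$ be a group, not necessarily finite, which acts on $V$ by parallel symplectic automorphisms preserving a compatible metric. If a finite group acts on $V$, an invariant metric and an invariant connection always exist.

On $V\times_BV$ consider power series in $\hbar$ whose coefficients are smooth functions, fibrewise holomorphic in the holomorphic case. Give them the fibrewise product of $\cR$, invert $\hbar$, and call the resulting sheaf $\cW^0$. Let $\cW=\Omega^\bullet_B\otimes\cW^0$, with the tensor product taken over the functions on $B$. The connection acts on $\cW$ as a derivation. Put
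\[
 q(u,v)=\hbar^{-1}\omega(Ru,v),\qquad H(y)=\tfrac12q(y,y).
\]
Then $q$ is a symmetric form on $V_\C$ with values in two-forms, and $\nabla q=0$ by the Bianchi identity. On $\cW$ one has $\nabla^2=[H(y)-H(z),\,\cdot\,]$.

Let $\cC$ be the graded algebra over $\Omega^\bullet_B[[\hbar]][\hbar^{-1}]$ generated by the sections of $V_\C$, placed in degree one, with the Clifford relations
\[
 uv+vu=q(u,v).
\]
Antisymmetrization identifies $\cC$, compatibly with $\nabla$, with the forms with values in $\Lambda V_\C$. Modulo forms of positive degree, the product is the exterior product. The operator $[v,\,\cdot\,]$ lowers the exterior degree, so
\begin{equation}\label{eq:trace}
 \textstyle\int vc=(-1)^{|c|}\int cv\qquad\text{for } v\in V_\C,\ c\in\cC.
\end{equation}
The element $\varpi=\frac\hbar2\sum\Pi^{ij}e_ie_j$ satisfies $[\varpi,v]=Rv$. Hence $\nabla^2=[\varpi,\,\cdot\,]$ on $\cC$.

For $k\in\Gamma$ let $P_k=\cW^0\otimes\cC[2n]$. This is a locally free graded left $\cW$-module of finite rank. Define $d_k=\nabla+\delta_k$ by
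\[
 \delta_k(a\otimes c)=\sum_i a\,y^i\otimes e_ic-(-1)^{|c|}\sum_i a\,(kz)^i\otimes ce_i.
\]
Modulo forms of positive degree this is the Koszul complex \eqref{eq:koszul}.

\begin{lemma}\label{lem:square}
The operator $d_k^2$ is left multiplication by $H(y)-H(z)$.
\end{lemma}

\begin{proof}
The operators $\nabla$ and $\delta_k$ anticommute, because $k$ and the tautological section $\sum y^i\otimes e_i$ are parallel. The two sums in $\delta_k$ also anticommute. Split $y^i\star y^j$ and $z^i\star z^j$ into symmetric and antisymmetric parts. Since $k$ preserves $q$ and $\Pi$, the squares of the two sums send $a\otimes c$ to
\[
 aH(y)\otimes c-a\otimes\varpi c\qquad\text{and}\qquad-aH(z)\otimes c+a\otimes c\varpi.
\]
Adding $\nabla^2(a\otimes c)=[H(y)-H(z),a]\otimes c+a\otimes[\varpi,c]$ gives the claim.
\end{proof}

This square does not depend on $k$. Therefore the sheaves
\[
 \cE(k,k')=\sHom_\cW(P_k,P_{k'})
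\]
are complexes, and composition makes them a sheaf of differential graded categories. The substitution $z\mapsto kz$ identifies $\cE(k_0,k_1)$ with $\cE(k_0k,k_1k)$, compatibly with composition.

\begin{lemma}\label{lem:generator}
The complex $\cE(gk,k)$ has a single cohomology sheaf. It is $K_{V^g}$, in degree $\ell_g$, with a generator $\sigma_g$ which restricts on every fibre to the class of $\nu_g$.
\end{lemma}

\begin{proof}
Filter by the degree of forms on $B$. By Lemma \ref{lem:moyal} with parameters and the fibrewise Poincar\'e lemma, the first page is $\Omega^\bullet_B[[\hbar]][\hbar^{-1}]\cdot\nu_g$, supported on $V^g$. Since $\nu_g$ is parallel, its differential is the de Rham differential of $B$. The Poincar\'e lemma on $B$ finishes the proof.
\end{proof}

We regard the supports as subsets of $V$ through the coordinate $y$. Composition $P_{gh}\to P_h\to P_1$ then defines morphisms in the derived category
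\[
 \mu_{g,h}:K_{V^g}[-\ell_g]\otimes K_{V^h}[-\ell_h]\longrightarrow K_{V^{gh}}[-\ell_{gh}],
\]
which are associative and unital. As explained in Section \ref{sec:outline}, $\mu_{g,h}$ corresponds to a class
\[
 c(V;g,h)\in H^r(V^{g,h},K)=H^r(B,K).
\]
Its degree is $r=\ell_g+\ell_h-\ell_{g,h}$ in the smooth case, and $r=\ell_g+\ell_h+\ell_{gh}-2\ell_{g,h}$ in the holomorphic case. For finite $\Gamma$, this is the real rank of $\Theta$.

\begin{lemma}\label{lem:natural}
The class $c(V;g,h)$ commutes with pull-back along smooth maps, does not depend on $\nabla$, and is multiplicative in direct sums.
\end{lemma}

\begin{proof}
Pull-back gives maps of the complexes $\cE$ which preserve composition and the generators. This proves the first claim. The second follows by joining two connections over $B\times\R$. For $V=V_1\oplus V_2$, the Clifford algebra of $V$ is the tensor product of those of $V_1$ and $V_2$, and $d_k$ is the sum of the two differentials. The tensor product of morphisms is compatible with composition and sends $\sigma_g\otimes\sigma_g$ to $\sigma_g$. So $\mu_{g,h}$ is the product of the morphisms for $V_1$ and $V_2$. Thom classes are multiplicative as well, which gives the third claim.
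\end{proof}

\subsection{Polarized bundles}

Let $U$ be a unitary representation of $\Gamma$ and $L$ a Hermitian line bundle on $B$. We call $V$ \emph{polarized} if it is the real bundle underlying $U\otimes L$ in the smooth case, or $(U\otimes L)\oplus(U^*\otimes L^*)$ in the holomorphic case. In both cases $V_\C=(U\otimes L)\oplus(U^*\otimes L^*)$. Put
\begin{align*}
 a&=\age_U(g)+\age_U(h)-\age_U(gh),\\
 b&=\age_{U^*}(g)+\age_{U^*}(h)-\age_{U^*}(gh),
\end{align*}
and $d=\dim_\C(U^{gh}/U^{g,h})$. These are integers. Since $\age_U(g)+\age_{U^*}(g)=\ell_g/2$, we have $2(a+b)=\ell_g+\ell_h-\ell_{gh}$.

\begin{proposition}\label{prop:polarized}
Let $V$ be polarized and $x=c_1(L)$. Then
\begin{equation}\label{eq:polarized}
 c(V;g,h)\,\eu(V^{gh}/V^{g,h})=
 \begin{cases}x^{a+b}&\text{in the smooth case},\\ (-1)^bx^{a+b}&\text{in the holomorphic case}.\end{cases}
\end{equation}
If $\Gamma=\langle g,h\rangle$ is finite, then $c(V;g,h)=\eu(\Theta)$.
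\end{proposition}

\begin{proof}
Use a unitary connection on $L$ with curvature $F$, and put $t=F/\hbar$. Then $x$ is the class of $\ii\hbar t/2\pi$. A basis of $U$ and a local frame of $L$ give dual bases $u_j$ of $U\otimes L$ and $v_j$ of $U^*\otimes L^*$. In $\cC$ the $u_j$ anticommute with each other, so do the $v_j$, and
\[
 u_jv_l+v_lu_j=t\,\delta_{jl}.
\]
For a given $g$ choose the basis so that $gu_j=\zeta_ju_j$, and put
\[
 s_g=\prod_{\zeta_j\ne1}\big(t+(\zeta_j-1)u_jv_j\big).
\]
The elements $u_jv_j$ do not depend on the frame of $L$ and are parallel. So $s_g$ is a parallel global section of $\cC$ of degree $\ell_g$. We claim that
\begin{equation}\label{eq:spin}
 s_g\,v=(gv)\,s_g\quad(v\in V_\C),\qquad s_gs_h=t^{a+b}s_{gh}.
\end{equation}
It suffices to check this with $t$ an indeterminate. The Clifford algebra then acts faithfully on $\Lambda U[t]$, where $u_j$ acts by exterior multiplication and $v_j$ by $t$ times contraction. The element $s_g$ acts as $t^{\ell_g/2}\Lambda(g)$, and both identities follow.

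By the first identity, right multiplication by $s_g$ is a closed morphism $P_{gk}\to P_k$. Its component of form degree zero is $\prod_{\zeta_j\neq1}(\zeta_j-1)\vol(N_g)$. For $\zeta=e^{2\pi\ii\theta}$ with $0<\theta<1$ one has $\zeta-1=\ii e^{\pi\ii\theta}|\zeta-1|$. Therefore the component of form degree zero of $(\ii\hbar/2\pi)^{\ell_g/2}s_g$ is
\[
 e^{-\pi\ii\age_{U^*}(g)}\Big(\frac\hbar{2\pi}\Big)^{\ell_g/2}\det(1-g|_{N_g})^{1/2}\vol(N_g).
\]
Compare this with \eqref{eq:nu}. The generator $\sigma_g$ is represented by the global cocycle $(\ii\hbar/2\pi)^{\ell_g/2}s_g$ in the smooth case, and by $e^{\pi\ii\age_{U^*}(g)}$ times this cocycle in the holomorphic case. By the second identity in \eqref{eq:spin}, the class of $\sigma_g\sigma_h$ in $H^\bullet(V^{gh},K)=H^\bullet(B,K)$ is the right hand side of \eqref{eq:polarized}. By definition it is also the Gysin image of $c(V;g,h)$ under $V^{g,h}\to V^{gh}$, which is the left hand side.

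Now let $\Gamma$ be finite. In the smooth case, $V^{gh}/V^{g,h}=L^{\oplus d}$ and $\Theta=L^{\oplus(a+b-d)}$. In the holomorphic case, $V^{gh}/V^{g,h}=(L\oplus L^*)^{\oplus d}$, and \eqref{eq:rank} gives $\Theta=L^{\oplus(a-d)}\oplus(L^*)^{\oplus(b-d)}$. So $\eu(\Theta)$ also satisfies \eqref{eq:polarized}. If $L=\cO(1)$ on $\C P^N$ with $N$ large, we may cancel the power of $x$ and obtain $c(V;g,h)=\eu(\Theta)$.

For general $B$, pass to the sphere bundle of $L^{\oplus(N+1)}$. This is injective on cohomology in degrees up to $2N$, and there $L$ is pulled back from $\cO(1)$ on $\C P^N$. Lemma \ref{lem:natural} finishes the proof.
\end{proof}

\subsection{The constant case}\label{sec:constant}

A complex symplectic representation need not have an invariant Lagrangian subspace, so the holomorphic case requires one more computation. It is here that we use infinite groups.

\begin{proposition}\label{prop:constant}
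In the holomorphic case let $B$ be a point and $g,h\in\Sp(n)$. If $\ell_g+\ell_h+\ell_{gh}=2\ell_{g,h}$, then $c(V;g,h)=1$. Otherwise $c(V;g,h)=0$.
\end{proposition}

\begin{proof}
The second claim holds for reasons of degree. For the first we take $\Gamma=\Sp(n)$ and $V=\mathbb H^n$. All subspaces below are quaternionic, so their orthogonal and symplectic complements agree. We begin with two special cases.

\emph{Step 1: inverse pairs.} Every $w\in\Sp(n)$ is conjugate into $U(n)$, so $V=U\oplus U^*$ as a representation of $w$. Apply \eqref{eq:polarized} to the pair $(w^{-1},w)$ and to $\cO(1)$ on $\C P^N$. Here $a=b=d$, so $c=1$. Restricting to a point, we see that $\mu_{w^{-1},w}$ is the Thom class of $V^w$ in $V$.

\emph{Step 2: transversal pairs.} Call $(g,h)$ transversal if $\ell_{gh}=\ell_g+\ell_h$. Then $V^{gh}=V^g\cap V^h$, and the sum map $S:N_g\oplus N_h\to N_{gh}$ is an isomorphism. We claim that $\mu_{g,h}$ is the tautological isomorphism, that is, $\nu_g\wedge\nu_h=\nu_{gh}$. This identity goes back to \cite{NS}, and we include a proof.

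With determinants computed in symplectic bases, we have
\[
 \vol(N_g)\wedge\vol(N_h)=\det(S)\vol(N_{gh}).
\]
Moreover $\det S>0$, since $S$ is $\mathbb H$-linear. The symplectic adjoint $S^*$ is the pair of projections to $N_g$ and $N_h$, and $\det S^*=\det S$. On $N_{gh}$,
\[
 1-gh=(1-g)h+(1-h)=S\circ\big((1-g)\oplus(h^{-1}-1)\big)\circ S^*\circ h.
\]
Hence $\det(1-gh|_{N_{gh}})=\det(S)^2\det(1-g|_{N_g})\det(1-h|_{N_h})$. Taking positive square roots proves the claim.

\emph{Step 3: the general case.} Let $Y$ be the orthogonal complement of $V^{g,h}$ in $V^{gh}$, and put $\lambda=\dim Y=\ell_{g,h}-\ell_{gh}$. On $Y$ one has $h=g^{-1}$, and $1-h$ is injective. So $Z=(1-h)Y$ has dimension $\lambda$ and lies in $N_g\cap N_h$. In particular $V^g$ and $V^h$ lie in $Z^\perp$. If $y\in Y\cap Z^\perp$, then
\[
 |y-hy|^2=2\operatorname{Re}\langle y,y-hy\rangle=0,
\]
so $y=0$. Thus $V=Y\oplus Z^\perp$.

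Define $w$ to be $h$ on $Y$ and the identity on $Z^\perp$. For $y\in Y$ and $v\in Z^\perp$ we have $\langle hy,v\rangle=\langle y,v\rangle$. Hence $w\in\Sp(n)$, with $V^w=Z^\perp$ and $\ell_w=\lambda$. Put $g'=gw$ and $h'=w^{-1}h$. Then $g'$ fixes $V^g\oplus Y$ and $h'$ fixes $V^h\oplus Y$. Since $\ell$ is subadditive, it follows that $\ell_{g'}=\ell_g-\lambda$ and $\ell_{h'}=\ell_h-\lambda$. So the pairs $(g',w^{-1})$ and $(w,h')$ are transversal. By hypothesis,
\[
 \ell_{g'}+\ell_{h'}=\ell_g+\ell_h-2\lambda=\ell_{gh}.
\]
As $g'h'=gh$, the pair $(g',h')$ is transversal too. Associativity gives
\[
 \mu_{g,h}\circ(\mu_{g',w^{-1}}\otimes\mu_{w,h'})=\mu_{g',h'}\circ(1\otimes\mu_{w^{-1},w}\otimes1).
\]
By Steps 1 and 2, $\mu_{g,h}$ is therefore the restriction to $V^{gh}$ of the Thom class of $V^w$. The subspaces $V^{gh}=Y\oplus V^{g,h}$ and $V^w=Z^\perp$ meet transversally in $V^{g,h}$. So this restriction is the Thom class of $V^{g,h}$ in $V^{gh}$, which means that $c(V;g,h)=1$.
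\end{proof}

\subsection{The splitting principle}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We may assume that $B$ is connected. An invariant compatible metric reduces the structure group of $V$ to the centralizer of $\Gamma$ in $U(n)$ or $\Sp(n)$, which is a compact Lie group. After a pull-back which is injective on cohomology, the structure group reduces further to a maximal torus of this centralizer.

Decompose the fibre into weight spaces of the torus. Each of them is $\Gamma$-invariant. In the smooth case each weight space gives a polarized summand of $V$. In the holomorphic case each pair of opposite nonzero weights gives a polarized summand, and the weight zero gives a summand pulled back from a point. The equality $c(V;g,h)=\eu(\Theta)$ holds for each summand by Propositions \ref{prop:polarized} and \ref{prop:constant}. Both sides are natural and multiplicative, so it holds for $V$.
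\end{proof}

\section{Cup product in the general case}\label{sec:general}

\subsection{Comparison with the linear model}

Let $B$, $f$, $\Gamma$ and $\tau$ be as in Lemma \ref{lem:darboux}. Choose a $\Gamma$-invariant symplectic connection $\nabla$ on $V=f^*TX$. On a small fibrewise convex neighbourhood $N$ of the zero section of $V\times_BV$ we have the map
\[
 p:N\to X\times X,\qquad(b,y,z)\mapsto(\tau_by,\tau_bz).
\]
Each $k\in\Gamma$ determines a direct summand $p^{-1}\cM_k$ of $p^{-1}\cM$, supported on $\{y=kz\}$. Locally on $B$ it is the pull-back of one of the summands $\cM_k$ from the proof of Theorem \ref{thm:local}. In this subsection $\hbar$ is inverted in all sheaves.

\begin{proposition}\label{prop:gauge}
In the derived category of sheaves on $N$ there are isomorphisms
\[
 p^{-1}R\sHom_\cR(\cM_k,\cM_{k'})\cong\cE(k,k'),\qquad k,k'\in\Gamma,
\]
which are compatible with composition. On the fibre over $b$ they are given by the Koszul resolutions in the chart $\tau_b$.
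\end{proposition}

\begin{proof}
Near the zero section, the charts identify the fibrewise Moyal algebra of $V$ with the sheaf of smooth families of sections of $\cA$. The de Rham differential of $B$ thus induces a flat connection $D$ on it. The difference $D-\nabla$ is a one-form on $B$ with values in fibrewise derivations, given by series of differential operators. Such a derivation is determined by its values on the $y^i$. Applying it to $[y^i,y^j]=\hbar\Pi^{ij}$ and using the Poincar\'e lemma shows that it is inner. Hence
\[
 D=\nabla+[r,\,\cdot\,]
\]
for a unique one-form $r$ with values in the Moyal algebra which vanishes on the zero section. By uniqueness $r$ is $\Gamma$-invariant. Flatness says that $H+\nabla r+r^2$ is central, so it is a two-form on $B$.

On $\cW$ the induced connection is $D=\nabla+[\rho,\,\cdot\,]$, where $\rho=r(y)-r(z)$. The second factor has the opposite product, so the two central terms cancel:
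\begin{equation}\label{eq:MC}
 H(y)-H(z)+\nabla\rho+\rho^2=0.
\end{equation}
Locally on $B$, the space $N$ is open in $B\times\grp_0\times\grp_0$ and $D$ is the differential along $B$. By the Poincar\'e lemma, $p^{-1}\cR\to(\cW,D)$ is a quasi-isomorphism. Likewise $p^{-1}\cM_k$ is resolved by
\[
 \cW_k=\cW\big/\textstyle\sum_i\cW\,(y^i-(kz)^i)
\]
with the differential $D$. Since $r$ is invariant under $k$, the element $\rho$ kills the generator of $\cW_k$. So the differential of $\cW_k$ equals $\nabla+\rho$, with $\rho$ acting by left multiplication.

By Lemma \ref{lem:square} and \eqref{eq:MC}, $\widetilde P_k=(P_k,d_k+\rho)$ is a differential graded module over $(\cW,D)$. Morphisms of $\cW$-modules commute with $\rho$ in the graded sense. Therefore
\[
 \sHom_\cW(\widetilde P_k,\widetilde P_{k'})=\cE(k,k')
\]
as complexes, with the same composition. By \eqref{eq:trace}, the augmentation $a\otimes c\mapsto(\int c)\,[a]$ is a surjective chain map $\widetilde P_k\to\cW_k$. It is a quasi-isomorphism, because on the graded pieces of the filtration by form degree it is the Koszul resolution.

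We next check that $\sHom_\cW(\widetilde P_k,-)$ computes the derived functor. This is a local question. Let $Q$ be the Koszul resolution of $\cM_k$ in one fixed chart, and put $Q'=\cW\otimes_{p^{-1}\cR}p^{-1}Q$. Near any point, the map $Q'\to\cW_k$ lifts to a chain map $Q'\to\widetilde P_k$, since $Q$ is a bounded complex of free modules of finite rank. Modulo forms of positive degree, the lift is a map between finite free resolutions of the same module, hence locally a homotopy equivalence. Lift a contraction of its cone to a $\cW$-linear map $\eta$. The commutator of $\eta$ with the differential is the identity plus a nilpotent operator, so the cone itself is contractible. Thus $\widetilde P_k$ is locally homotopy equivalent to $Q'$, which proves the assertion.

Derived extension of scalars along $p^{-1}\cR\to(\cW,D)$ takes $p^{-1}\cM_k$ to $\cW_k\simeq\widetilde P_k$. It therefore induces morphisms
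\[
 p^{-1}R\sHom_\cR(\cM_k,\cM_{k'})\to R\sHom_\cW(\widetilde P_k,\widetilde P_{k'})=\cE(k,k'),
\]
compatible with composition. Locally they are given by $p^{-1}\sHom(Q,\cM_{k'})\to\sHom_\cW(Q',\cW_{k'})$, so they are isomorphisms by the Poincar\'e lemma. The construction commutes with restriction to a point of $B$, where $\widetilde P_k$ becomes $Q_k$. This gives the last claim.
\end{proof}

\subsection{The cup product}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Let $g$ be a loop at $x$. By Lemma \ref{lem:moyal}, a $g$-equivariant Darboux chart at $x$ gives an element $[\nu_g]$ of the stalk of $\cH^\ell(\cD)$ at $g$. It is $\hbar^{\ell/2}$ times a generator.

This element does not depend on the chart. Indeed, join two charts by a family over $B=\R$ with $f$ constant. By Proposition \ref{prop:gauge} and Lemma \ref{lem:generator}, the elements $[\nu_g]$ form a section over $\R$ of a constant sheaf. Translating a chart along $V^g$ gives charts at the nearby fixed points and leaves $Q_g$, $Q_1$ and $\nu_g$ unchanged. So the elements $[\nu_g]$ form a continuous section $\sigma$. It is $\grp$-invariant because it is canonical.

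Now let $B$ be a connected component of $X_2$ and $f:B\to X$ the projection. The relations between $g$ and $h$ are constant along $B$, so they generate a fixed finite group $\Gamma$ of automorphisms of $f$. Choose a family of charts and apply Proposition \ref{prop:gauge} to $k=gh,h,1$. The isomorphisms match the pull-backs of $\sigma$ with $\sigma_g$, $\sigma_h$ and $\sigma_{gh}$, since they do so on each fibre.

Near the zero section, $p$ induces submersions $V^{gh}\to\tX$ and $V^{g,h}\to X_2$. They exhibit $V^{g,h}$ as an open and closed part of $V^{gh}\times_{\tX}X_2$. On this part the pull-back of $\mu$ is $\mu_{g,h}$, by compatibility with composition. Hence the class of $\mu$ pulls back to $c(V;g,h)$ under $V^{g,h}\to X_2$. On the zero section this map is the inclusion of $B$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The section $\sigma$ defines a morphism $\Bbbk[-\ell]\to\cD$. By Theorem \ref{thm:local}, its cone has finitely many cohomology sheaves, each killed by a power of $\hbar$. Therefore
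\[
 HH^\bullet(\cA\rtimes\grp)\cong H^{\bullet-\ell}(\tX,\Bbbk)[\hbar^{-1}]=H^{\bullet-\ell}(\tX,\C)((\hbar)).
\]
This is a subalgebra of $\mathbb H^\bullet(\tX,\cD[\hbar^{-1}])=H^{\bullet-\ell}(\tX,K)$. By Theorems \ref{thm:linear} and \ref{thm:compare}, the product on the latter is \eqref{eq:product}.
\end{proof}

\begin{remark}
One may also invert $\hbar$ in the sheaves $\cR$ and $\cM$ before taking $\Ext$. The proof shows that the result is then $H^{\bullet-\ell}(\tX,K)$, with the same product. The two versions agree when $\tX$ has finite dimensional cohomology.
\end{remark}

\section{Chen--Ruan and virtual orbifold cohomology}\label{sec:consequences}

\subsection{The algebraic case}

\begin{proof}[Proof of Theorem \ref{thm:GK}]
Differential operators extend to holomorphic functions, so $\cA$ determines an equivariant quantization $\cA^\an$ of $M^\an$. We show that analytification is an isomorphism of algebras
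\begin{equation}\label{eq:an}
 HH^\bullet(\cA\rtimes\Gamma)\to HH^\bullet(\cA^\an\rtimes\Gamma).
\end{equation}
The theorem then follows from Theorem \ref{thm:main}.

Let $W\subset M\times M$ be open and affine. The ring $\cR(W)$ is Noetherian, so $\cM_{gk}(W)$ has a resolution $Q$ by free modules of finite rank. Modulo $\hbar$ it remains exact under localization and analytification. Hence it induces free resolutions of $\cM_{gk}$ on $W$ and of $\cM_{gk}^\an$ on $W^\an$. In particular the derived pull-back of $\cM$ is $\cM^\an$. This defines \eqref{eq:an} and shows that it is multiplicative.

Both sides of \eqref{eq:an} are the $\Gamma\times\Gamma$-invariants in the non-equivariant $\Ext$ groups. By the Mayer--Vietoris sequence, it suffices to compare the latter on each $W$. The sheaves $\cM_k$ and $\cM_k^\an$ have no higher cohomology on affine and Stein open sets respectively. So we must show that
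\[
 \Hom(Q,\cM_k(W))[\hbar^{-1}]\to\Hom(Q,\cM^\an_k(W^\an))[\hbar^{-1}]
\]
is a quasi-isomorphism.

The $\hbar$-adic filtrations on both sides are complete and exhaustive. Let $Y\subset M^g$ be the intersection of $W$ with the graphs of $gk$ and $k$, a smooth affine variety. In each power of $\hbar$, the $E_1$ term is the $\Ext$ group between the structure sheaves of the two graphs. It consists of the regular, respectively holomorphic, sections of
\[
 \Lambda^{\bullet-\ell}TY\otimes\Lambda^\ell N_g\cong\Omega_Y^{\bullet-\ell}.
\]
The differential $d_1$ is the de Rham differential, up to sign. On the analytic side this is Lemma \ref{lem:moyal} in Darboux charts, and the algebraic $E_1$ term is a subcomplex of the analytic one. By Grothendieck's theorem \cite{Gro}, the algebraic and holomorphic de Rham cohomologies of $Y$ agree. So our map is an isomorphism on $E_2$. By the Eilenberg--Moore comparison theorem \cite[Thm.~5.5.11]{Wei}, it is a quasi-isomorphism.
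\end{proof}

\begin{remark}
In the Zariski topology, inverting $\hbar$ commutes with $\Ext^\bullet(\cM,-)$, because the space is Noetherian. So Theorem \ref{thm:GK} also holds with $\hbar$ inverted in the sheaves, as in \cite{GK}. For affine $M$, the $\hbar$-adically completed bar complex is homotopy equivalent to a resolution by finitely generated projective modules. Hence \eqref{eq:def} is then the Hochschild cohomology of the crossed product used in \cite{DE}, and Theorem \ref{thm:GK} is the multiplicative version of the main theorem of that paper.
\end{remark}

\subsection{The smooth case}

\begin{example}\label{ex:plane}
Let $\mathbb Z_2$ act on $\C P^2$, with the Fubini--Study form, by $\operatorname{diag}(-1,1,1)$. An invariant quantization exists by Fedosov's construction \cite{Fed}. The twisted sectors are a line, with $\ell=2$, and a point, with $\ell=4$. So $HH^2$ has a basis consisting of the hyperplane class $x$ and the unit $\sigma$ of the line. The classes $x^2$ and $x\sigma$ are linearly independent.

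Over the line, the bundle $\Theta$ for the pair $(g,g)$ is the normal bundle $\cO(1)$. Thus \eqref{eq:product} gives $\sigma^2=x^2$, and
\[
 (ax+b\sigma)^2=(a^2+b^2)\,x^2+2ab\,x\sigma
\]
vanishes only for $a=b=0$. With the product of \cite{PPTT} one has $\sigma^2=0$. The two graded algebras are therefore not isomorphic.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The first claim is Proposition \ref{prop:born}. Since $\ell_{gh}\le\ell_g+\ell_h$, the increasing filtration of $H^{\bullet-\ell}(\tX)$ by the value of $\ell$ is multiplicative. Only the components of $X_2$ with $\ell_{gh}=\ell_g+\ell_h$ contribute to the associated graded product. On these $\Theta=0$, the map $m$ is a finite covering, and $m_*$ is the sum over its fibres. This is the product of \cite{PPTT}. The last claim is Example \ref{ex:plane}.
\end{proof}

\begin{remark}
The discrepancy arises in \cite[Sec.~4.4]{PPTT}. There a product of twisted cocycles is discarded because it is exact in every fibre of the Weyl bundle. This only shows that its class lies in a higher step of the filtration by form degree. The identity $s_gs_h=t^{a+b}s_{gh}$ in \eqref{eq:spin} exhibits the curvature term that remains.
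\end{remark}

\appendix
\section{Comparison with bornological Hochschild cohomology}

We are in the smooth case. Let $A=\Gamma_c(\grp_1,t^{-1}\cA)$ be the deformed convolution algebra, with the bornology of \cite[Sec.~A.6]{PPTT}. Its Hochschild cohomology $H^\bullet(A,A)$ is computed by the bounded bimodule maps from the bar resolution over $\Bbbk$ to $A$. The cup product is the Yoneda product \cite[Sec.~A.4, A.5]{PPTT}. Recall that a resolution is called allowable if it has a bounded linear contraction. Any map between two allowable projective resolutions which lifts the identity is a bounded homotopy equivalence \cite[Sec.~A.3]{PPTT}.

\begin{proposition}\label{prop:born}
The graded algebras $H^\bullet(A,A)$ and $\Ext^\bullet(\cM,\cM)$ are isomorphic.
\end{proposition}

\begin{proof}
The $j$-th term of the bar resolution consists of compactly supported sections on $\grp_1^{j+2}$. Consider the map $(k_0,\dots,k_{j+1})\mapsto(t(k_0),s(k_{j+1}))$. Through it, this term becomes the space of compactly supported sections of an equivariant $\cR$-module $\cB_j$ on $\grp_0\times\grp_0$. Likewise $A=\Gamma_c(\cM)$. Bimodule maps between these spaces are the same as equivariant maps of $\cR$-modules. Let $\cF^j\subset\sHom_\cR(\cB_j,\cM)$ be the subsheaf of maps which are bounded on compactly supported sections. Then the Hochschild complex is the complex of invariant global sections of $\cF^\bullet$.

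Let $U=U_1\times U_2$ be a small open set. Choose a locally finite partition of unity $\varphi_i$ on $U_1$ with compact supports. Choose $\chi_i\in C_c^\infty(U_1)$ equal to $1$ near the support of $\varphi_i$. The map $a\mapsto\sum_i\chi_i\otimes(\varphi_i\star a)$, applied to the first tensor factor, is a bounded contraction of $\Gamma_c(U,\cB_\bullet)\to\Gamma_c(U,\cM)$. So $\cB_\bullet$ is a resolution of $\cM$. We obtain a morphism $\cF^\bullet\to R\sHom(\cM,\cM)$, and hence a map $H^\bullet(A,A)\to\Ext^\bullet(\cM,\cM)$. This map is multiplicative, since both products are computed by lifting cocycles to chain maps of the bar resolution and composing.

Cover $\grp_1$ by open sets on which $s$ and $t$ are injective. A subordinate partition of unity, applied to the two outer factors, exhibits $\Gamma_c(U,\cB_j)$ as a direct summand of a module $\Gamma_c(U,\cR)\,\hat\otimes\,E$, for a bornological $\Bbbk$-module $E$. So $\cF^j$ is locally a direct summand of the sheaf of bounded maps from $E$ to $\cM$. The latter is an $\cR$-module, hence soft. Since $\grp$ is proper, $\cF^j$ is acyclic for invariant global sections.

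It remains to show that $\cF^\bullet\to R\sHom(\cM,\cM)$ is a quasi-isomorphism. Over $U$, let $Q$ be the direct sum of the Koszul resolutions of the summands $\cM_k$. Lift the identity of $\cM$ to a chain map $Q\to\cB_\bullet$. We must show that $\cF^\bullet(U)\to\Hom(Q,\cM)(U)$ is a quasi-isomorphism. Both complexes are $\hbar$-adically complete and torsion free, so we may work modulo $\hbar$. There Hadamard's lemma and a partition of unity give a bounded contraction of $\Gamma_c(U,Q)\to\Gamma_c(U,\cM)$, as in \cite[Lemma 44]{Con}. Thus $\Gamma_c(U,Q)$ and $\Gamma_c(U,\cB_\bullet)$ are allowable projective resolutions of the same $C_c^\infty(U)$-module. The map between them is a bounded homotopy equivalence, which proves the claim.
\end{proof}

\end{document}
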